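\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}\newcommand{\fl}{\mathfrak l}\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}\newcommand{\fs}{\mathfrak s}\newcommand{\ft}{\mathfrak t}
\newcommand{\cW}{\mathcal W}\newcommand{\cN}{\mathcal N}\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}\newcommand{\cU}{\mathcal U}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\Sp}{\mathrm{Sp}}
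\newcommand{\PGL}{\mathrm{PGL}}\newcommand{\std}{\mathrm{std}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\dv}{div}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}

\begin{document}

\title[Epsilon dichotomy for general spherical varieties]{Epsilon Dichotomy for General Spherical Varieties at Almost All Toral Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a spherical variety of a split $p$-adic group whose generic Borel stabilizer is connected modulo the center. We determine the multiplicities of $X$ on the supercuspidal packets attached to a density one set of characters of elliptic tori. The multiplicity of a representation is the number of lifts of its parameter to the dual group of $X$ that satisfy an epsilon dichotomy condition. The root numbers are those of a minuscule symplectic representation, which we read off from the colors of $X$. The stabilizer need not be reductive, the torus may be wild, and $p$ is arbitrary.
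\end{abstract}
\maketitle

\section{Introduction and main results}

Let $F$ be a finite extension of $\Q_p$, $G$ a split connected reductive group over $F$, and $X=G/H$ a spherical variety. The local problem of the relative Langlands program is to compute $\dim\Hom_{H(F)}(\pi,\C)$ from the Langlands parameter of $\pi$. Two mechanisms are expected to govern the answer.

The first is functoriality. Sakellaridis and Venkatesh \cite[\S16]{SV} predict that the parameters in the spectrum of $X$ lift to a dual group $\hat G_X$, and that multiplicities are accounted for by the different lifts.

The second is epsilon dichotomy: a symplectic root number selects the distinguished member of a packet. This goes back to Tunnell, Saito and Prasad \cite{Tun,Sai,Pra}. It is the content of the local Gan--Gross--Prasad conjecture \cite{GGP}, proved for tempered Bessel models by Waldspurger and Beuzart-Plessis. Wan and Zhang \cite{WZ} stated such a conjecture for ten further strongly tempered varieties. Assuming the local Langlands conjecture, multiplicity formulas and a weak form of their conjecture for smaller models, they proved it for the packets that are induced or endoscopic. In \cite{WZ3} they extended the conjecture to all strongly tempered varieties without type N roots. They expect that for a general $X$ the answer combines the two mechanisms, and leave its formulation open \cite[Remark 1.1]{WZ3}. The dual Hamiltonian space of Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV} points in the same direction.

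In this paper we give the combined statement, and prove it for the packets attached to almost all characters of elliptic tori. The proof treats all varieties at once and uses no integral representation of an $L$-function.

The closest earlier results valid for large classes of $X$ concern unramified representations \cite{Sak}, tame supercuspidal representations on symmetric spaces \cite{HM,Zha}, and character formulas for coregular pairs \cite{BW}. For Galois pairs, C.~Wang \cite{Wan} compared the multiplicities of regular supercuspidal representations with Prasad's conjecture.

\subsection{The varieties and the main results}

Fix a nontrivial character $\psi$ of $F$, a Borel subgroup $B=TN$, and a homomorphism $\ell:H\to\mathbb G_a$ over $F$. Put $Z_{G,H}=Z_G\cap H$. Let $\mathring X$ be the open $B$-orbit, and let $A=T/T_0$ be the quotient through which $T$ acts faithfully on $\mathring X/N$. We assume the following.
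\begin{enumerate}
\item[(A1)] The group $T_0/Z_{G,H}$ is connected.
\item[(A2)] Either $\ell=0$ and $X$ is quasi-affine, or the following three conditions hold. A cocharacter of $G$ normalizes $H$ and scales $\ell$ with weight $2$. The group $B/Z_{G,H}$ acts freely on $\mathring X$. Every simple root is of type T or $(U,\psi)$ (see \S\ref{sec:sph}).
\end{enumerate}
Condition (A1) is the connectedness condition of \cite{BZSV}, weakened by the center. It excludes type N roots. The second case of (A2) covers the Whittaker model, the Bessel models and the split Whittaker inductions of \cite{WZ}. In that case $\hat G_X$ is the dual group of $G/Z_{G,H}$.

Each $z\in H^1(F,G)$ gives a pure inner form $(G_z,X_z)$. For $y\in X_z(F)$ let $H_y$ be the stabilizer and $\ell_y$ the transport of $\ell$. For a representation $\pi$ of $G_z(F)$ put
\[
m(\pi)=\sum_{y\in G_z(F)\backslash X_z(F)}\dim\Hom_{H_y(F)}(\pi,\psi\circ\ell_y).
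\]

We now define the symplectic representation. The group $\hat G_X$ has maximal torus $\hat A$ and Weyl group $W_X$, and its weights are cocharacters of $A$. A \emph{color} is a $B$-stable prime divisor of $X_{\bar F}$. A simple root $\alpha$ \emph{moves} a color if the minimal parabolic $P_\alpha$ does not preserve it.

\begin{defn}
A \emph{triangle} consists of three simple roots $\alpha_1,\alpha_2,\alpha_3$ and three colors $D_{12},D_{13},D_{23}$ such that $\alpha_i$ and $\alpha_j$ move $D_{ij}$. Let $\Theta$ be the union, over all triangles, of the $W_X$-orbits of $\frac12(\alpha_1^\vee+\alpha_2^\vee+\alpha_3^\vee)$.
\end{defn}

The basic example is the trilinear variety $\PGL_2^3/\PGL_2$. We will see that $\Theta$ is the set of weights of a sum $V_\Theta$ of distinct minuscule symplectic representations of $\hat G_X$.

Each spherical root $\sigma$ that is a root of $G$, and is not of type $(U,\psi)$, comes with a pair of $B$-orbits (Proposition \ref{prop:c}). For simple $\sigma$ these are its two colors. Call $\sigma$ \emph{inert} if the Galois group interchanges the pair, and let $\eta_\sigma$ be the resulting quadratic character. The basic example is the quotient of $\PGL_2$ by a nonsplit torus. An inert root belongs to a direct factor $\Sp_{2m}(\C)$ of $\hat G_X$, with standard representation $\std_\sigma$. Put
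\[
V_X=V_\Theta\oplus\bigoplus_{\sigma\text{ inert}}\std_\sigma\otimes(1\oplus\eta_\sigma),
\]
a representation of $\hat G_X\times W_F$.

Let $s\in\hat A$, and let $\phi_X$ be a parameter with values in the connected centralizer $\hat G_{X,s}$. A superscript $-$ denotes the $(-1)$-eigenspace of $s$, or the corresponding set of weights. The class of $\sum_{v\in\Theta^-/\pm}v$ modulo $2$ defines a double cover of $\hat G_{X,s}$ (\S\ref{sec:E}). Let $\nu(\phi_X,s)=1$ if $\phi_X$ lifts to this cover, and $-1$ otherwise. Define
\begin{equation}\label{eq:eps}
\epsilon_X(\phi_X,s)=\nu(\phi_X,s)\,\epsilon(\tfrac12,V_X^-\circ\phi_X)\prod_{\sigma\text{ inert}}\eta_\sigma(-1)^{\dim\std_\sigma^-/2}.
\end{equation}
If the class above is that of a character $\eta$ of $\hat G_{X,s}$, then $\nu=\eta\circ\phi_X(-1)$. This is the normalizing sign of \cite{WZ3}.

Finally we describe the packets. An elliptic torus $S$ and a character $\theta$ of $S(F)$ give a parameter $\phi:W_F\to\hat G$. Near the identity $\theta(\exp x)=\psi(\lambda(x))$ for some $\lambda\in\fs^*(F)$. We call $\lambda$ \emph{generic} if it avoids finitely many explicit proper subspaces (\S\ref{sec:par}). Let $\varpi$ be a uniformizer and $\Omega$ a compact open set of generic elements. We say that $\phi$ has \emph{type $(\Omega,n)$} if $\lambda\in\varpi^{-2n}\Omega$. For large $n$, the component group $S_\phi$ of the centralizer $Z_\phi$ is abelian. In \S\ref{sec:pack} we attach to $\phi$ a packet $\Pi_\phi$ of supercuspidal representations, with a bijection $\pi\mapsto\chi_\pi$ onto the characters of $S_\phi$. A \emph{lift} of $\phi$ is a $\hat G_X$-conjugacy class of parameters $\phi_X:W_F\to\hat G_X$ whose image in $\hat G$ is conjugate to $\phi$. It comes with a map $S_{\phi_X}\to S_\phi$.

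\begin{thm}\label{main}
Assume {\rm(A1)} and {\rm(A2)}. For every $S$ and $\Omega$ there is an $n_0$ such that the following holds for all $\phi$ of type $(\Omega,n)$ with $n\ge n_0$. Each lift $\phi_X$ carries an explicit character $\omega_{\phi_X}$ of $S_{\phi_X}$ with these properties.
\begin{enumerate}
\item For every $\pi\in\Pi_\phi$,
\[
m(\pi)=\#\{\text{lifts }\phi_X\text{ of }\phi:\ \chi_\pi|_{S_{\phi_X}}=\omega_{\phi_X}\}.
\]
\item We have $\omega_{\phi_X}(s)=\epsilon_X(\phi_X,s)$ for every $s\in Z_{\phi_X}$ such that $\phi_X$ takes values in $\hat G_{X,s}$.
\end{enumerate}
\end{thm}

The condition in (2) holds for central $s$. It holds for all $s$ when the derived group of $\hat G_X$ is simply connected. The values of $\omega_{\phi_X}$ at the remaining $s$ can depend on the Whittaker normalization. They are given by the cocycle of Proposition \ref{prop:c}.

\begin{cor}\label{cor1}
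If $Z_{G,H}=1$, then $\sum_{\pi\in\Pi_\phi}m(\pi)$ is the number of fixed points of $\phi(W_F)$ on $\hat G/\hat G_X$. In particular the packet is distinguished if and only if $\phi$ factors through $\hat G_X$.
\end{cor}

\begin{cor}\label{cor2}
Let $(G,H)$ be one of the eight split models of \cite[Table 1]{WZ}, with its representation $\rho_X$, and let $\phi$ be a parameter of $G/Z_{G,H}$ as in the theorem. Then $\Pi_\phi$ has exactly one distinguished member. It has multiplicity one and character $\epsilon_X(\phi,\cdot)$. It lives on the split group if and only if $\epsilon(\frac12,\rho_X\circ\phi)=1$.
\end{cor}

This includes $E_7$, and packets that are neither induced nor endoscopic. For $X=\GL_{2m}/\mathrm{Res}_{E/F}\GL_m$, with $E/F$ quadratic, there is no triangle and one inert root, and \eqref{eq:eps} is the sign of Prasad and Takloo-Bighash \cite{PTB}. In general the theorem says that, in this range, every epsilon dichotomy is generated by trilinear and toric configurations of $B$-orbits.

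\begin{rmk}
The generic elements form an open cone whose complement has measure zero. So among the $\lambda\in\fs^*(F)$ in a growing ball, the proportion covered by the theorem tends to one. When $\hat A$ contains regular elements of $\hat G$, the same holds if we count characters of twisted forms of $A$, that is, parameters coming from $\hat G_X$. When $p\nmid|W|$, every discrete parameter trivial on the Deligne $\SL_2$ comes from a pair $(S,\theta)$ \cite{K3}.
\end{rmk}

\begin{rmk}
The theorem does not prove the conjectures of \cite{SV,WZ} in full. It says nothing about parameters of small depth, non-generic $\lambda$, or non-split $G$. Also, we do not assume a local Langlands correspondence. The packets are the explicit ones of \S\ref{sec:pack}. We show that their members have the character on $S(F)$ that Kaletha's recipe \cite{K1,K2,FKS} assigns to $\phi$, up to a constant of modulus one. We do not verify endoscopic identities for them.
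\end{rmk}

\subsection{Organization of the paper}
Section \ref{sec:pre} recalls facts on spherical varieties and defines the packets. Section \ref{sec:str} explains the strategy. Section \ref{sec:mult} proves Theorem \ref{main}(1). Section \ref{sec:coc} computes the cocycle that defines $\omega_{\phi_X}$. Section \ref{sec:root} proves Theorem \ref{main}(2) and the corollaries.

\section{Preliminary}\label{sec:pre}

\subsection{Notation}
Let $\Gamma$ be the Galois group of $F$, $\Phi$ the set of roots, $W$ the Weyl group, and $\bar N$ the opposite of $N$. We write $w_\alpha$ for a reflection. Fix root vectors $E_{-\alpha}$ over $F$ for the simple roots, and put $x_{-\alpha}(t)=\exp(tE_{-\alpha})$.

Suppose $\Gamma$ acts linearly on a lattice and $v\neq0$ lies in it. We write $F_v$ and $F_{\pm v}$ for the fixed fields of the stabilizers of $v$ and $\{\pm v\}$. We call $v$ \emph{symmetric} if they differ, and then $\eta_v$ is the quadratic character of $F_v/F_{\pm v}$.

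For a torus $S$, the Tate--Nakayama pairing $\la\,,\ra$ identifies $H^1(F,S)$ with the dual of $\pi_0(\hat S^\Gamma)$. The cocycle in $Z^1(W_F,\hat S)$ attached to a character $\theta$ is written $a_\theta$. We abbreviate $\epsilon(\frac12,\cdot,\psi)$, for the self-dual measure, to $\epsilon(\cdot)$.

\subsection{Spherical varieties}\label{sec:sph}
For a $B$-orbit $Y$, let $A_Y$ be the quotient of $T$ acting faithfully on $Y/N$. Let $\fa_Y^*\subset\ft^*$ be the dual of its Lie algebra, and put $\rk Y=\dim A_Y$. For $\chi\in X^*(A_Y)$ let $f_\chi$ be a nonzero function on $Y$ with $f_\chi(by)=\chi(b)^{-1}f_\chi(y)$. For the open orbit we write $\fa^*$ and $r=\dim A$. Every orbit has rank at most $r$.

Let $\alpha$ be simple. Suppose that $Y$ is open in $P_\alpha Y$ and that $\alpha^\vee$ is nonzero on $\fa_Y^*$. Then $(Y,\alpha)$ is of type U, T or N \cite{Kn2}. In type N we have $2\alpha\in X^*(A_Y)$ and $\alpha\notin X^*(A_Y)$. In the other two types, for $y\in Y$,
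\begin{equation}\label{eq:line}
f_\chi(x_{-\alpha}(t)y)=f_\chi(y)\prod_j(1-p_j(y)t)^{\la\chi,v_j\ra},
\end{equation}
where $j$ runs over the $B$-orbits in $P_\alpha Y\setminus Y$. In type U there is one orbit, and $v=\alpha^\vee$. In type T there are two, with $v_++v_-=\alpha^\vee$ and $\la\alpha,v_\pm\ra=1$, and $p_+-p_-$ is a nonzero multiple of $f_{-\alpha}$.

The type of a simple root is its type on $\mathring X$. In that case the $v_j$ are the valuations $v_D$ of the colors it moves. A root of type U is of type $(U,\psi)$ if $\ell_y\ne0$ on $\fh_y\cap\mathfrak p_\alpha$ for $y\in\mathring X$.

Let $M=\{(y,\xi)\in X\times\fg^*:\xi|_{\fh_y}=\ell_y\}$ be the twisted cotangent bundle, and let $\mu(y,\xi)=\xi$. When $\ell=0$ we use the following facts.
\begin{enumerate}
\item[(F1)] \cite{KS} Let $\Sigma$ be the set of spherical roots, normalized to be primitive in the root lattice. By (A1) it lies in $X^*(A)$. It is the set of simple coroots of $\hat G_X$, which embeds in the dual group of $G/Z_{G,H}$. If $\sigma$ is a root of $G$, its $\SL_2$ is the corresponding root $\SL_2$. If $\sigma=\alpha+\alpha'$ with $\alpha,\alpha'$ simple and orthogonal, its $\SL_2$ maps diagonally to those of $\alpha$ and $\alpha'$.
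\item[(F2)] \cite{Kn1}, \cite[Table 1]{KS} If the stabilizer of $\mathring X$ is larger than $B$, then neither $\mu(M)$ nor $\hat A$ contains a regular semisimple element. If it equals $B$, then $N$ acts freely on $\mathring X$ and $\fa^*$ contains regular elements. In that case each $\sigma\in\Sigma$ is one of the following:
\begin{enumerate}
\item[(a)] a simple root of type T;
\item[(b)] $\alpha+\alpha'$, with $\alpha,\alpha'$ simple, orthogonal and of type U, and $\sigma^\vee=\alpha^\vee=\alpha'^\vee$ in $X_*(A)$;
\item[(c)] $\alpha+\beta=w_\beta\alpha$, with $\alpha,\beta$ simple, $\la\alpha,\beta^\vee\ra=-1$ and $\beta$ of type U.
\end{enumerate}
\item[(F3)] \cite[\S\S1.4, 2.1]{Lun} The color of a root $\alpha$ of type U is moved by a second root $\alpha'$ exactly in case (b). Let $D$ be moved by a root of type T. Then $\la\alpha,v_D\ra\le1$ for every $\alpha$ of type T, with equality if and only if $\alpha$ moves $D$.
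\end{enumerate}
When $\ell\ne0$, we let $\Sigma$ be the set of all simple roots, so that $W_X=W$. Fact (F3) still applies to the underlying variety.

\subsection{Toral parameters}\label{sec:par}
Give $\C^\Phi$ a basis $\mathsf e_\alpha$ and the symplectic form in which $\mathsf e_\alpha,\mathsf e_{-\alpha}$ are a hyperbolic pair for each $\alpha>0$. Let $\cN$ be the group of symplectic automorphisms that permute the lines $\C\mathsf e_\alpha$ through an element of $W$. Let $\dot w\in\cN$ send $\mathsf e_\alpha$ to $\mathsf e_{w\alpha}$ for all $\alpha>0$. The $2$-cocycle of the $\dot w$ is the one computed for Tits lifts in \cite[Lemma 2.1.A]{LS}. So there is a homomorphism $\mathsf n:\cN\to N_{\hat G}(\hat T)$ that sends $\dot w$ to the Tits lift of $w$, and a diagonal element $(g_\alpha)$ to $\prod_{\alpha>0}\alpha(g_\alpha)$.

Let $\varrho:\Gamma\to W$ be a homomorphism, and let $S$ be the twist of $T$ by $\varrho$. We assume that $S/Z_G$ is anisotropic. Fix unitary $\chi$-data $\chi_\alpha:F_\alpha^\times\to\C^\times$. The monomial representation $\bigoplus_{\alpha\in\Phi/\Gamma}\Ind\chi_\alpha$ gives a homomorphism $W_F\to\cN$. Its composite $j$ with $\mathsf n$ is the embedding of Langlands and Shelstad. To a character $\theta$ of $S(F)$ we attach $\phi=a_\theta\cdot j$.

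Let $\ft^\circ\subset\ft^*$ be the complement of the root hyperplanes and of the subspaces $w\fa_Y^*$ with $w\in W$ and $\rk Y<r$. Put $\fa^\circ=\fa^*\cap\ft^\circ$. An element of $\fs^*(F)\subset\ft^*(\bar F)$ is \emph{generic} if it lies in $\ft^\circ$.

From now on $\theta(\exp x)=\psi(\lambda(x))$ on a fixed small lattice, where $\lambda=\varpi^{-2n}\lambda_0$ and $\lambda_0\in\Omega$. Constants in $O(\cdot)$ are independent of $n$ and $\lambda_0$. At the cost of shrinking the lattice, we may change $\lambda_0$ by $O(\varpi^{2n})$.

Let $E$ be the splitting field of $S$. The orders of the characters $\alpha^\vee\circ\phi|_{W_E}$ tend to infinity with $n$. A group is not a union of $|\Phi|$ subgroups of index greater than $|\Phi|$. So for large $n$ the group $\phi(W_E)$ contains a regular element of $\hat T$. Moreover no $w\ne1$ fixes $\phi|_{W_E}$, since $w\lambda-\lambda$ is large. Hence $Z_\phi=\hat S^\Gamma$.

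\subsection{The packets}\label{sec:pack}
Let $\xi_0\in\fg^*$ be $1$ on each $E_{-\alpha}$, and $0$ on $\ft$ and the other root spaces. By Kostant's theorem \cite{Kos}, $\xi_0+\bar\fn^\perp$ is a trivial $\bar N$-torsor over $\ft^*/W$. So it has an $F$-point with the same invariants as $\lambda_0$. Embed $S$ as the centralizer of this point, in such a way that the point is $\lambda_0$. The conjugacy class of this embedding is locally constant in $\lambda_0$, and is unchanged when $\lambda_0$ is scaled by a square.

For $z\in H^1(F,S)$ we get $S\subset G_z$. We will define a representation $\pi_z$ of $G_z(F)$, and put
\[
\Pi_\phi=\{\pi_z\},\qquad\chi_{\pi_z}=\la z,\cdot\ra.
\]
The construction is the orbit method of Howe and Duflo \cite{How,Duf}. For tame tori and double covers see also \cite{FK}. We drop $z$ from the notation.

Write $\fg=\fs\oplus\fm$. The space $\fm(F)$ is symplectic for $\lambda_0([x,x'])$. Let $\cW$ be its smooth Heisenberg representation, so that $\cW(x)\cW(x')=\psi(\frac12\lambda_0[x,x'])\cW(x+x')$. It is the tensor product of representations $\cW_O$, indexed by the orbits $O$ of $\pm\Gamma$ on $\Phi$. Let $S(F)$ act on $\cW_O$ by the Weil representation that factors through $\alpha\in O$ and has character
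\begin{equation}\label{eq:weil}
\tr\cW_O(t)=\gamma_O\prod_{\alpha\in O/\Gamma}\chi_\alpha(\alpha(t)-1)\,|\alpha(t)-1|_{F_\alpha}^{-1/2},\qquad|\gamma_O|=1.
\end{equation}

We check that this action exists. For asymmetric $\alpha$ it is the Schr\"odinger model twisted by $\chi_\alpha\circ\alpha$. For symmetric $\alpha$, take the intertwining operators of $t\in F_\alpha^1$ with trace $|t-1|^{-1/2}$. Their cocycle is the Weil index of a fixed multiple of the norm form scaled by
\[
\frac{t_1+1}{t_1-1}+\frac{t_2+1}{t_2-1}=\frac{2(t_1t_2-1)}{(t_1-1)(t_2-1)};
\]
see \cite{AP}. Hence a constant times $\chi_\alpha(t-1)$ splits the cocycle.

Fix an $S(F)$-invariant norm on $\fg(F)$ that is the maximum of norms on $\fs$ and $\fm$. Let $\fg_R$ and $\fm_R$ be the balls of radius $R$. For $R\ge R_0$, let $\cW_R\subset\cW$ be the space of vectors fixed by the dual lattice of $\fm_R$. It is finite-dimensional and irreducible under $\fm_R$. An open subgroup of $S(F)$ that is independent of $n$ acts trivially on it.

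For $n$ large in terms of $R$, put $K_R=\exp(\varpi^n\fg_R)$ and $J_R=S(F)K_R$. Define
\[
\kappa_R(t\exp(\varpi^nx))=\theta(t)\,\psi(\varpi^{-n}\lambda_0(x))\,\cW(t)\cW(x_\fm)\quad\text{on }\cW_R.
\]
This is an irreducible representation of $J_R$, because
\[
\exp(\varpi^nx)\exp(\varpi^nx')=\exp\varpi^n\big(x+x'+\tfrac12\varpi^n[x,x']+O(\varpi^{2n})\big).
\]
Heisenberg theory gives $\kappa_R=\Ind_{J_{R_0}}^{J_R}\kappa_{R_0}$. Nearby $\lambda_0$ give forms on $\fm$ that are isometric by $S$-equivariant maps close to $1$. So the module $\cW_R$ is locally constant in $\lambda_0$, and $\kappa_R$ is unchanged when $\lambda_0$ moves by $O(\varpi^{2n})$. Put $\pi_z=\ind_{J_R}^{G(F)}\kappa_R$.

We will use the following consequence of the implicit function theorem.
\begin{equation}\label{eq:conj}
\parbox{0.8\textwidth}{For $R$ large, every element of $\lambda_0+O(\varpi^n)$ in $\fg^*(F)$ is $K_R$-conjugate to an element of $\lambda_0+O(\varpi^n)$ in $\fs^*(F)$.}
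\end{equation}

\begin{lemma}
For large $n$ the $\pi_z$ are irreducible, supercuspidal and distinct. Let $C$ be a fixed compact set of strongly regular elements of $S(F)$. For large $n$ and $t\in C$,
\[
\tr\pi_z(t)=\gamma\,|\det(1-t\,|\,\fm)|^{-1/2}\sum_{w\in N_G(S)(F)/S(F)}\theta(wt)\prod_{\alpha\in\Phi/\Gamma}\chi_\alpha(\alpha(wt)-1),
\]
where $\gamma=\prod_O\gamma_O$.
\end{lemma}

\begin{proof}
For small $\varepsilon$, the group $K_\varepsilon$ acts on $\kappa_{R_0}$ by the scalar $\psi\circ\lambda\circ\log$. So an element $g$ that intertwines $\kappa_{R_0}$ carries some point of $\lambda_0+O(\varpi^n)$ to another such point. By \eqref{eq:conj} and the regularity of $\lambda_0$, we get $g\in J_R$. As $\kappa_R$ is irreducible, $g\in J_{R_0}$. Hence $\pi_z$ is irreducible and supercuspidal. The same argument shows that $\pi_z\simeq\pi_{z'}$ forces the two embeddings of $S$ to be conjugate, so that $z=z'$.

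Since $t$ is regular elliptic, $\tr\pi_z(t)$ is the finite Frobenius sum over the $g\in G(F)/J_{R_0}$ with $g^{-1}tg\in J_{R_0}$. Such an element $g^{-1}tg$ is $K_R$-conjugate into $S(F)$, so $g\in N_G(S)(F)K_R$. The sum therefore equals $\sum_w\tr\kappa_R(wt)$. For large $R$ this is given by \eqref{eq:weil}.
\end{proof}

\section{The strategy of the proof}\label{sec:str}

The fiber of $\mu$ over $\lambda_0$ is a finite union of torsors under twisted forms of $A$. Mackey theory shows that $m(\pi_z)$ counts rational orbits on this fiber, subject to a condition on their stabilizers. This step is the familiar orbit method; compare \cite{HM,NV}. We then show that the condition on the stabilizer is exactly the condition for $\phi$ to lift to $\hat G_X$. This gives Theorem \ref{main}(1), with $\omega_{\phi_X}$ defined by the class of the torsor.

The classes of all these torsors come from a single cocycle on $W_X$, which we compute by calculations in rank one. It is a classical limit of Sakellaridis's functional equations \cite{Sak}, and it resembles Teleman's gluing of Coulomb branches \cite{Tel}. Its divisor, modulo coboundaries, is given by the triangles.

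It remains to compare two signs, one from the cocycle and one from the root number. Their ratio depends only on a homomorphism from $\Gamma$ to a Weyl group, and it satisfies a product formula. We globalize this homomorphism so that all other inertia groups are generated by reflections. Induction on the rank then shows that the ratio is $1$.

\section{The multiplicity formula and the lifts}\label{sec:mult}

If the stabilizer of $\mathring X$ is larger than $B$, then $\phi$ has no lift, by (F2) and \S\ref{sec:par}. The first step in the proof of Proposition \ref{prop:m} shows that all multiplicities vanish. So from now on we assume that this stabilizer is $B$. In particular $\dim X=\dim N+r$.

\subsection{The moment map}

The following lemma is essentially due to Knop \cite{Kn1,Kn2}.

\begin{lemma}\label{lem:Z}
We have $\mu^{-1}(\ft^\circ)=\bigsqcup_{w\in W/W_X}wZ$, where $Z$ is a connected component that maps isomorphically onto $\mathring X/N\times\fa^\circ$. The multiset of restrictions of the positive roots to $T_0$ is stable under $W_X$.
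\end{lemma}

\begin{proof}
The preimage of the regular semisimple set is $G\times^{N_G(T)}\mu^{-1}(\ft^*_{\rm reg})$, and $M$ is smooth and irreducible. So $\mu^{-1}(\ft^*_{\rm reg})$ is smooth of pure dimension $2r$, and $W$ permutes its components transitively.

Since $\fn^\perp_{\rm reg}=N\times\ft^*_{\rm reg}$, this variety is also $\mu^{-1}(\fn^\perp_{\rm reg})/N$. The part of $\mu^{-1}(\fn^\perp)$ over a $B$-orbit $Y$ is empty, or is an affine bundle of rank $\operatorname{codim}Y$ over $Y\times\fa_Y^*$. So the part of $\mu^{-1}(\ft^*_{\rm reg})$ over $Y$, when nonempty, maps smoothly onto $Y/N\times\fa_{Y,\rm reg}^*$ with connected fibers of dimension $r-\rk Y$. Over $\ft^\circ$ only orbits of rank $r$ remain, and each gives one component.

When $\ell=0$, the stabilizer of the component $Z$ over $\mathring X$ is Knop's little Weyl group $W_X$. When $\ell\ne0$, every simple reflection preserves $Z$, by the first two calculations in the proof of Proposition \ref{prop:c}.

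If $(y,\lambda)\in Z$, then $T_0$ fixes $y$ and acts on the tangent space $T_yX=\fb/\ft_0$. The preimage of $W_X$ in $N_G(T)$ preserves $Z$, so it preserves the weights of this action.
\end{proof}

Let $\cI$ be the set of fixed points of $\varrho(\Gamma)$ on $W/W_X$. It indexes the components $Z_i$, defined over $F$, of the preimage under $\mu$ of the generic part of $\fs^*$. Let $S_{0,i}\subset S$ be the kernel of the action on $Z_i$, and put $S_i=S/S_{0,i}$. Then $Z_i$ is an $S_i$-torsor over the generic part of $\fs_i^*\subset\fs^*$.

When we treat one $i$, we conjugate all the data so that $i=W_X$. Then $\varrho(\Gamma)\subset W_X$, and $S_{0,i}$ and $S_i$ are twists of $T_0$ and $A$.

\subsection{The lifts}

\begin{prop}\label{prop:lift}
For each $i\in\cI$ there is a character $\zeta_i$ of $(S_{0,i}/Z_{G,H})(F)$ which, on a dense open set, is a constant multiple of
\begin{equation}\label{eq:zeta}
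\prod_{\alpha\in\Phi/\Gamma,\ \alpha|_{S_{0,i}}\ne1}\chi_\alpha(\alpha(t)-1).
\end{equation}
The lifts of $\phi$ are partitioned by $\cI$. There are $|S_i(F)/S(F)|$ lifts of index $i$ if $\theta\zeta_i$ is trivial on $S_{0,i}(F)$, and none otherwise. Each of them has centralizer $\hat S_i^\Gamma$.
\end{prop}

\begin{proof}
In Steps 1 to 3 we replace $G$ by $G/Z_{G,H}$. So $T_0$ is a torus and $\hat T_0=\hat T/\hat A$.

\emph{Step 1: a splitting.} Let $\Phi_0$ be the set of nontrivial restrictions of roots to $T_0$. For $g\in\cN$ over $w\in W_X$, write $g\mathsf e_{w^{-1}\alpha}=g_\alpha\mathsf e_\alpha$. For $\beta\in\Phi_0$ put $g_\beta=\prod_{\alpha\mapsto\beta}g_\alpha$. We have $g_\alpha g_{-\alpha}=\operatorname{sgn}(\alpha)\operatorname{sgn}(w^{-1}\alpha)$, so Lemma \ref{lem:Z} gives $g_\beta g_{-\beta}=1$. Hence
\[
\iota(a\,\mathsf n(g))=\Big(a\prod_{\beta\in\Phi_0/\pm}\beta(g_\beta),\ w\Big),\qquad a\in\hat T,
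\]
is a homomorphism from the preimage of $W_X$ in $N_{\hat G}(\hat T)$ to $\hat T_0\rtimes W_X$. Its kernel is $\hat A$.

\emph{Step 2: the image of $j$.} Let $g$ be the monomial representation that defines $j$. Transfer of Weil groups corresponds to inclusion of multiplicative groups. So on $W_{F_\beta}$ the function $g_\beta$ is the character $\chi_\beta=\prod\chi_\alpha|_{F_\beta^\times}$, where $\alpha$ runs over the $W_{F_\beta}$-orbits above $\beta$.

Thus $\iota\circ j$ is the parameter of a character $\zeta_i$ of $S_{0,i}(F)$, with one factor for each orbit of $\pm\Gamma$ on $\Phi_0$. For asymmetric $\beta$ the factor is $\chi_\beta(\beta(t))$. For symmetric $\beta$ it is $\chi_\beta(\delta)$, where $\beta(t)=\delta/\bar\delta$; in particular $\chi_\beta$ is then trivial on $F_{\pm\beta}^\times$. The corresponding factors of \eqref{eq:zeta} are $\chi_\beta(-\beta(t))$ and $\chi_\beta(\delta-\bar\delta)\chi_\beta(\delta)$. These agree with the factors of $\zeta_i$ up to constants.

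\emph{Step 3: the image of $\hat G_X$.} The group $\iota(N_{\hat G_X}(\hat A))$ is the graph of a cocycle $b:W_X\to\hat T_0$. We claim that $b$ is a coboundary.

Let $\sigma\in\Sigma$ be a root of $G$. By conjugating from a simple root we find $g\in\cN$ over $w_\sigma$ with two properties. First, $\mathsf n(g)$ lies in the $\SL_2$ of $\sigma$, hence in $\hat G_X$. Second, $g$ permutes suitable multiples of the $\mathsf e_\alpha$, $\alpha\ne\pm\sigma$. As $w_\sigma$ fixes every $\beta$, we get $g_\beta=1$. So $b(w_\sigma)=1$.

Let $\sigma=\alpha+\alpha'$ be as in (b). Then $\alpha'=-\alpha$ on $T_0$, and $\dot w_\alpha\dot w_{\alpha'}$ permutes the basis vectors other than those of $\pm\alpha,\pm\alpha'$. By (F1) we get $b(w_\sigma)\in\alpha(\C^\times)$. On the other hand $w_\sigma(a)/a=\alpha((\alpha'^\vee-\alpha^\vee)(a))$ for $a\in\hat T_0$. The pairs $\{\alpha,\alpha'\}$ for different $\sigma$ are disjoint, since $\alpha^\vee-\alpha'^\vee$ vanishes on $\Sigma$. So the characters $\alpha'^\vee-\alpha^\vee$ of $\hat T_0$ are independent, and one $a$ works for all $\sigma$. This proves the claim.

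\emph{Step 4: counting.} Fix a homomorphism $\phi_X^0:W_F\to N_{\hat G_X}(\hat A)$ over $\varrho$, and write its image as $a_{\theta^0}j$. Steps 2 and 3 give $\theta^0\zeta_i=1$ on $S_{0,i}(F)$. This identity pulls back to the original group $G$, to which we now return.

Let $\phi_X$ be a lift, and let $\phi(u)\in\hat T$ be regular. We may conjugate $\phi_X(u)$ into $\hat A$, uniquely up to $W_X$. The image of $\phi_X$ is then $g^{-1}\phi g$ with $g\in N_{\hat G}(\hat T)$. So $\phi_X$ normalizes $\hat A$, and we define its index to be $gW_X\in\cI$. This is well defined because $Z_\phi\subset\hat T$.

For the same reason, the lifts of index $W_X$ are in bijection with the characters $\theta_X$ of $S_i(F)$ that pull back to $\theta/\theta^0$, through $\theta_X\mapsto a_{\theta_X}\phi_X^0$. Their centralizer is $\hat S_i^\Gamma$. Such characters exist if and only if $\theta/\theta^0=\theta\zeta_i$ is trivial on $S_{0,i}(F)$, and then there are $|S_i(F)/S(F)|$ of them.
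\end{proof}

\subsection{The multiplicity formula}
Suppose that $\theta\zeta_i$ is trivial on $S_{0,i}(F)$. Then the restriction of $\lambda$ to $\fs_{0,i}$ is bounded, so we can choose $\lambda_i\in\fs_i^*(F)$ with $\lambda_i=\lambda_0+O(\varpi^{2n})$. Let $Z_{i,z}$ be the fiber of $Z_i$ over $\lambda_i$, twisted by $z$.

\begin{prop}\label{prop:m}
For large $n$ we have $m(\pi_z)=\sum_i|Z_{i,z}(F)/S(F)|$, where $i$ runs over the elements of $\cI$ with $\theta\zeta_i$ trivial on $S_{0,i}(F)$.
\end{prop}

\begin{proof}
We drop $z$. By (A2), a $G$-automorphism of $X$ lets us replace $\ell$ by $\varpi^{-2n}\ell$ in the definition of $m$. Mackey theory gives
\[
m(\pi)=\sum_{y\in J_R\backslash X(F)}\dim\Hom_{J_R\cap H_y}\big(\kappa_R,\psi\circ\varpi^{-2n}\ell_y\big).
\]
A $J_R$-orbit contributes only if it contains a $J_{R_0}$-orbit that contributes for $R_0$.

\emph{The contributing orbits.} Suppose $y$ contributes for $R_0$. Restricting to $K_\varepsilon\cap H_y$ shows that $\lambda_0-\ell_y$ has norm $O(\varpi^n)$ on $\fh_y$. So $(y,\xi)\in M$ for some $\xi\in\lambda_0+O(\varpi^n)$. By \eqref{eq:conj} we may move $y$ within a $K_R$-orbit so that $(y,\xi)\in Z_i(F)$ for some $i$.

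Now $S_{0,i}(F)\subset J_R\cap H_y$, so $\theta\otimes\cW_R$ has a nonzero $S_{0,i}(F)$-invariant functional. Hence $\lambda$ is bounded on $\fs_{0,i}$, and $\lambda_i$ is defined. The map $Z_i(F)\to\fs_i^*(F)$ is a submersion, and over the generic set it is proper modulo $Z_G(F)$. After enlarging $R$ once more, we may therefore assume that $\xi=\lambda_i$.

The fibers over the $\lambda_i$ consist of finitely many $S(F)$-orbits, which are compact modulo $Z_G(F)$. The components $Z_i$ are closed and disjoint. So these orbits stay at a distance from one another that is bounded below, uniformly in $\lambda_0$. For large $n$ they lie in different $J_R$-orbits.

\emph{The contribution of one orbit.} We may assume $\lambda_0=\lambda_i$, so that $\lambda_0|_{\fh_y}=\ell_y$. Let $\fl$ be the projection of $\fh_y$ to $\fm$. It is isotropic, because $\ell_y$ vanishes on $[\fh_y,\fh_y]$. Its dimension is $\dim H-\dim T_0=\dim N$, so it is Lagrangian.

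If $tk\in J_R$ fixes $y$, with $t\in S(F)$ and $k\in K_R$, then $t$ moves $y$ by $O(\varpi^n)$. So $J_R\cap H_y$ is generated by $S_{0,i}(F)$ and the elements $\exp(\varpi^nx)$ with $x\in\fh_y$ bounded and $x_\fm\in\fm_R$. After twisting by the inverse of $\psi\circ\varpi^{-2n}\ell_y$, the latter act by $\cW(x_\fm)$.

The sum of $\fl\cap\fm_R$ and the dual lattice of $\fm_R$ is self-dual. So the $(\fl\cap\fm_R)$-invariant functionals on $\cW_R$ form a line. For large $R$ it is spanned by the restriction of the $\fl$-invariant functional on $\cW$. It remains to show that $S_{0,i}(F)$ acts on this functional through $\zeta_i$.

The torus $S_{0,i}/Z_{G,H}$ acts trivially on the $\cW_O$ whose roots are trivial on it. Realize the product of the other factors in the Schr\"odinger model for $\fl$ and an invariant complementary Lagrangian. There $t$ acts by its eigenvalue on the functional, times a linear change of variables of determinant of absolute value one. The latter has positive trace. By \eqref{eq:weil} the eigenvalue is a constant multiple of \eqref{eq:zeta}, so it equals $\zeta_i(t)$.
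\end{proof}

\subsection{The proof of Theorem \ref{main}(1)}
Let $c(i)\in H^1(F,S_i)$ be the class of the untwisted fiber of $Z_i$ over $\lambda_i$. For a lift $\phi_X$ of index $i$ we define
\[
\omega_{\phi_X}=\la c(i),\cdot\ra^{-1}.
\]
The torsor $Z_{i,z}$ has a rational point if and only if $z$ maps to $c(i)^{-1}$. This says that $\chi_{\pi_z}$ restricts to $\omega_{\phi_X}$. In that case there are $|S_i(F)/S(F)|$ rational orbits. Propositions \ref{prop:lift} and \ref{prop:m} now give the formula. \qed

\section{The cocycle of a spherical variety}\label{sec:coc}

\subsection{The calculations in rank one}
In this section $\lambda$ is a variable in $\ft^\circ$, and $\xi_\lambda=\xi_0+\lambda$. Since $\xi_\lambda$ is uniquely $N$-conjugate to $\lambda$, we may identify $\mu^{-1}(\ft^\circ)$ with $\{(y,\lambda):(y,\xi_\lambda)\in M\}$. The unique element of $\bar N$ that carries $\xi_\lambda$ to $\xi_{w\lambda}$ defines an action of $W$ on this variety.

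A rational point of $\mathring X$ identifies $Z$ with $A\times\fa^\circ$. The group $W_X$ acts on it by
\[
w(a,w^{-1}\lambda)=(c_w(\lambda)\,w(a),\lambda).
\]
Here $c$ is a $1$-cocycle on $W_X$ with values in the morphisms $\fa^\circ\to A$, for the action $(wf)(\lambda)=w(f(w^{-1}\lambda))$. We embedded $S$ through the Kostant slice. Therefore
\begin{equation}\label{eq:ci}
c(i)\text{ is the class of }\tau\mapsto c_{\varrho(\tau)}(\lambda_i).
\end{equation}

For $0\ne v\in X_*(A)$, let $[v]$ be the function $\lambda\mapsto v(\la\lambda,v\ra)$. Then $w[v]=[wv]$ and $[v][-v]=v(-1)$. Let $\cU$ be the group generated by these functions. They are defined over $\Q$.

\begin{prop}\label{prop:c}
For $\sigma\in\Sigma$ we have $c_{w_\sigma}=w_\sigma(b_\sigma)\,b_\sigma^{-1}\,\sigma^\vee(k_\sigma)$, where $k_\sigma$ is a constant and
\[
b_\sigma=\begin{cases}[v_+]&\text{in case \rm(a)},\\ 1&\text{in type }(U,\psi),\\ [\sigma^\vee]&\text{in case \rm(b)},\\ [\beta^\vee]^2&\text{in case \rm(c)}.\end{cases}
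\]
In case {\rm(c)}, let $Y$ be the open orbit in the color of $\beta$. Then $(Y,\alpha)$ is of type T, and we attach to $\sigma$ the two orbits in $P_\alpha Y\setminus Y$.

We have $k_\sigma\in F^\times$ unless $\sigma$ is inert. If $\sigma$ is inert, then $\sigma^\vee\in2X_*(A)$ and $k_\sigma^2\in F^\times$, and $\eta_\sigma$ is the character of $F(k_\sigma)/F$.
\end{prop}

A root divisible by $2$ in the character lattice is a long root of a direct factor $\Sp_{2m}$. This justifies the definition of $\std_\sigma$.

\begin{proof}
Let $Y$ have rank $r$ and be open in $P_\alpha Y$, of type U or T. Let $(y,\xi_\lambda)\in M$ with $y\in Y$, and put $a=\la\lambda,\alpha^\vee\ra$. A direct calculation gives $x_{-\alpha}(a)\xi_\lambda=\xi_{w_\alpha\lambda}$. So $w_\alpha$ sends $y$ to $y'=x_{-\alpha}(a)y$.

Choose $E\in\fh_y\cap(E_{-\alpha}+\fb)$ and put $q=\ell_y(E)$. The derivative of $f_\chi$ along $E$ vanishes at $y$, and $\xi_\lambda(E)=q$. With \eqref{eq:line} this gives
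\begin{equation}\label{eq:mom}
\sum_jp_j\la\lambda,v_j\ra=1-q.
\end{equation}

\emph{Type T.} Here $q=0$: if $\ell\ne0$ we only need $Y=\mathring X$, and then $\fh_y\cap\mathfrak p_\alpha$ is toral. So \eqref{eq:mom} gives $1-ap_\pm=\mp\la\lambda,v_\mp\ra(p_+-p_-)$. Since $w_\alpha v_+=-v_-$, we obtain
\[
f_\chi(y')/f_\chi(y)=\chi\Big(\frac{[v_+]}{w_\alpha[v_+]}(w_\alpha\lambda)\cdot\alpha^\vee(p_+-p_-)\Big).
\]
As $p_+-p_-$ is a multiple of $f_{-\alpha}$, this is the stated formula, with $k_\sigma^{-1}$ the value of $p_+-p_-$ at the base point. The Galois group acts on this value by the sign of its action on the two orbits. If it interchanges them, then $v_+=v_-$.

\emph{Type $(U,\psi)$.} Here $1-ap=q$, and $q$ is a nonzero eigenfunction of weight $-\alpha$ defined over $F$. So $c_{w_\alpha}=\alpha^\vee(k_\alpha)$ with $k_\alpha\in F^\times$.

In the remaining cases $\ell=0$.

\emph{Case (b).} The roots $\alpha$ and $\alpha'$ move the same color. So
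\[
f_\chi(x_{-\alpha}(t)x_{-\alpha'}(t')y)=f_\chi(y)(1-pt-p't'+p''tt')^{\la\chi,\sigma^\vee\ra}.
\]
By \eqref{eq:mom} we have $ap=ap'=1$. At $t=t'=a$ the bracket is therefore $a^2(p''-pp')$. The determinant $p''-pp'$ is an eigenfunction of weight $-\sigma$ defined over $F$. This gives the formula.

\emph{Case (c).} Apply $w_\beta$ first, with $a=\la\lambda,\beta^\vee\ra$. Now $ap=1$, so $y'$ lies in $Y$. The eigenfunction of weight $w_\beta\chi$ on $Y$ is the leading coefficient of $f_\chi$ along $x_{-\beta}$. At $y'$ its value is
\[
\lim_{t\to0}t^{-\la\chi,\beta^\vee\ra}f_\chi(x_{-\beta}(t)y')=f_\chi(y)(-a)^{-\la\chi,\beta^\vee\ra}.
\]
So, for a suitable rational base point of $Y/N$, the element $w_\beta$ acts as multiplication by $[\beta^\vee]$ followed by the isomorphism $w_\beta:A\to A_Y$.

By (F3), $\alpha$ does not move $\bar Y$, so $Y$ is open in $P_\alpha Y$. We have $\alpha=w_\beta\sigma\in X^*(A_Y)$, which excludes type N. Since $w_\sigma=w_\beta w_\alpha w_\beta$ lies in $W_X$, the reflection $w_\alpha$ preserves the component over $Y$. This excludes type U, in which $y'$ leaves the orbit. So $(Y,\alpha)$ is of type T. It remains to show that $w_\beta v_+=\beta^\vee$ for one of the two labelings.

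For $y\in Y$, consider the projective line $B\backslash P_\alpha$, which parametrizes the points of $P_\alpha y$ modulo $B$. Apart from $\bar Y$, only the colors moved by $\alpha$ meet this line, each in one point. If there are two such colors, they meet it in the same point. Indeed the function $p_+-p_-$ of $\mathring X$ has order $\la-\alpha,\beta^\vee\ra=1$ along $Y$.

Now let $\chi\in X^*(A)$ satisfy $\la\chi,\beta^\vee\ra=0$. Then $f_\chi$ restricts to an eigenfunction of weight $\chi$ on $Y$, and its divisor on the line is supported at that one point. So one of the two valuations, say $v_+$, kills all such $\chi$. Thus $w_\beta v_+$ is a multiple of $\beta^\vee$. Both pair to $1$ with $\sigma$, so they are equal.
\end{proof}

\subsection{The triangles}
The \emph{color graph} has one edge for each simple root of type T, joining the two colors that it moves.

\begin{lemma}\label{lem:tri}
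Every odd cycle of the color graph is a triangle, and the roots of a triangle are orthogonal. The set $\Theta$ lies in $X_*(A)$ and is the set of weights of a sum of distinct minuscule symplectic representations of $\hat G_X$. No element of $\Theta$ is proportional to a root of $\hat G_X$.
\end{lemma}

\begin{proof}
Let the cycle have edges $\alpha_1,\dots,\alpha_k$, and let $v_{j,j+1}$ be the valuation of the vertex between $\alpha_j$ and $\alpha_{j+1}$. Then $\la\alpha_1,v_{23}\ra=\la\alpha_1,\alpha_2^\vee\ra-1<0$.

If $k\ge5$, then $\la\alpha_1,v_{34}\ra\le0$ by (F3), and so $\la\alpha_1,\alpha_3^\vee\ra<0$. By symmetry $\alpha_j$ is adjacent to $\alpha_{j+2}$ for all $j$. As $k$ is odd, this is a cycle in the Dynkin diagram, which is impossible.

If $k=3$, the same formula gives $\la\alpha_1,\alpha_2^\vee\ra=\la\alpha_1,\alpha_3^\vee\ra$, and likewise after permuting the indices. So either all three pairs are adjacent or none is. Hence none is.

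It follows that $v_{12}=\frac12(\alpha_1^\vee+\alpha_2^\vee-\alpha_3^\vee)$. So $v=\frac12\sum\alpha_j^\vee=w_{\alpha_3}v_{12}$ is integral, and it is conjugate to $-v$. Let $\gamma\ne\pm\alpha_j$ be a coroot of $\hat G_X$. It is not in the span of the $\alpha_j$, so Bessel's inequality gives
\[
\sum_j|\la\gamma,\alpha_j^\vee\ra|\le\sum_j\la\gamma,\alpha_j^\vee\ra\la\alpha_j,\gamma^\vee\ra<4.
\]
Hence $|\la\gamma,v\ra|\le1$, and $v$ is minuscule. The sum $2\rho_X^+$ of the positive coroots of $\hat G_X$ pairs with $v$ to give $3$. This is odd, so the representation is symplectic. Finally, $v$ has disconnected support, so it is not proportional to a root.
\end{proof}

Let $\cD$ be the direct sum of the saturated rank one sublattices $L\subset X_*(A)$. Write $(v)\in\cD$ for $v$ placed in its own summand. The divisor map $\dv:\cU\to\cD$ sends $[v]$ to $(v)$, and its kernel consists of constants.

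By Shapiro's lemma, $H^1(W_X,\cD)$ has one summand $\Z/2$ for each orbit of lines $L$ on which some $w$ acts by $-1$. The component of a cocycle $n$ is the parity of the $L$-coordinate of $n_w$.

\begin{lemma}\label{lem:par}
The class of $\dv c$ is nonzero exactly at the lines spanned by elements of $\Theta$.
\end{lemma}

\begin{proof}
Put $n=\dv c$. By Proposition \ref{prop:c}, $n_{w_\sigma}=-(v_+)-(v_-)$ in case (a), and $n_{w_\sigma}\in2\cD$ in all other cases.

Take a triangle and $w=w_{\alpha_1}w_{\alpha_2}w_{\alpha_3}$. Then $n_w=n_{w_{\alpha_1}}+w_{\alpha_1}n_{w_{\alpha_2}}+w_{\alpha_1}w_{\alpha_2}n_{w_{\alpha_3}}$ is a sum of six terms. Exactly one of them, namely $-(w_{\alpha_1}v_{23})$, lies on the line of $v=\frac12\sum\alpha_j^\vee$. So the class is nonzero there.

Now let $O=-O$ be an orbit of primitive vectors not contained in $\Theta$. Since $v_-=-w_\alpha v_+$, the vertices with valuation in $O$ form a union of components of the color graph. It contains no triangle, so it is bipartite by Lemma \ref{lem:tri}. Choose signs $\varepsilon_D$ on these vertices that are opposite at the two ends of each edge.

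Work over $\bar F$. Choose $m>0$ such that the line bundle of $m\sum\varepsilon_DD$ has a $G$-linearization, and let $\tilde X$ be the complement of its zero section. It is a spherical variety for $G\times\Gm$ with the same $B$-orbits, spherical roots and Borel stabilizers. So Proposition \ref{prop:c} gives a cocycle $\tilde n$ for it. We have $X^*(\tilde A)=X^*(A)\oplus\Z\chi_0$, where $f_{\chi_0}$ has divisor $m\sum\varepsilon_DD$. By the choice of signs and (F3), $\chi_0$ pairs to zero with every simple coroot. So it is $W$-invariant.

The lines on which $\chi_0\ne0$ span a direct summand of $\tilde\cD$ that is a permutation module. The component of $\tilde n$ in it is therefore a coboundary. The image of this component in $\cD$ is congruent modulo $2$ to the $O$-component of $n$, as we see on the generators $w_\sigma$. So the class of $n$ vanishes at $O$.
\end{proof}

\begin{cor}\label{cor:c}
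The cocycle $c$ is cohomologous to $c^0c^1$. Here $c^1$ is the constant cocycle with $c^1_{w_\sigma}=\sigma^\vee(k_\sigma)$, and $c^0$ has values in $\cU$ and the following properties.
\begin{enumerate}
\item $c^0_w$ is a constant times $\prod_{v\in\Theta/\pm}[v]^{n_w(v)}$, and $n_w(v)$ is odd if $wv=-v$.
\item For each root $\gamma^\vee$ of $\hat G_X$, we have $c^0_{w_\gamma}=\gamma^\vee(f)^{-1}$ on the wall $\la\lambda,\gamma^\vee\ra=0$, where $f$ is a rational function on the wall defined over $\Q$.
\end{enumerate}
\end{cor}

\begin{proof}
Choose $t\in A(\bar F)$ with $\sigma(t)=k_\sigma^{-1}$ for all $\sigma$, and put $c_w^1=w(t)/t$. Then $c/c^1$ has values in $\cU$. By Lemma \ref{lem:par} we can achieve (1) by a coboundary that is regular on $\fa^\circ$.

The restriction of $c^0$ to each simple reflection is a coboundary in $\cU$, so the same holds for every reflection: $c^0_{w_\gamma}=w_\gamma(b)/b$. Along the wall, this function has divisor $-2\dv b$. That divisor is zero by (1) and Lemma \ref{lem:tri}. So $b$ restricts to the wall, and we take $f=\gamma\circ b$.
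\end{proof}

\section{The epsilon factor}\label{sec:root}

\subsection{Two signs}\label{sec:E}
Fix $s\in\hat A$ and a Levi subgroup $\hat L\supset\hat A$ of $\hat G_{X,s}$, with Weyl group $W_L$.

For a root $\gamma^\vee$ of $\hat L$, let $\Theta_\gamma=\{v\in\Theta^-:\la\gamma,v\ra=1\}$. By Lemma \ref{lem:tri}, the involution $v\mapsto\gamma^\vee-v$ of $\Theta_\gamma$ has no fixed point. So $|\Theta_\gamma|$ is even. This has two consequences. The permutation representation $\C[\Theta^-]$ of $W_L$ has trivial determinant. Also, the element
\[
z_s=\prod_{v\in\Theta^-/\pm}v(-1)\in A
\]
is killed by every $\gamma$. It is thus a quadratic character of $\pi_1(\hat L)$, and it defines the double cover used in \eqref{eq:eps}.

Let $k$ be any $p$-adic field, for any $p$, and let $\varrho:\Gamma_k\to W_L$ be any homomorphism. Let $A_\varrho$ be the twist of $A$. Choose a homomorphism $\varphi:W_k\to N_{\hat L}(\hat A)$ over $\varrho$. Choose $\lambda\in\fa_\varrho^*(k)$ such that $a_v=\la\lambda,v\ra$ is nonzero for all $v\in\Theta$. Let $\chi_v$ be the character of $k_v^\times$ on the weight line of $v$ in $V_\Theta$. Define
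\begin{align*}
C(\varrho,\lambda)&=\la\tau\mapsto c^0_{\varrho(\tau)}(\lambda),\,s\ra,\\
E(\varphi,\lambda)&=\nu(\varphi,s)\,\epsilon(\C[\Theta^-])\prod_{v\in\Theta^-/\Gamma_k}\chi_v(a_v)^{-1}.
\end{align*}
The number $E$ does not depend on the additive character, because $\C[\Theta^-]$ has trivial determinant.

\begin{prop}\label{prop:CE}
We have $C(\varrho,\lambda)=E(\varphi,\lambda)$.
\end{prop}

We first prove two lemmas.

\begin{lemma}\label{lem:ind}
The ratio $\delta(k,\varrho)=C/E$ is independent of $\varphi$ and $\lambda$.
\end{lemma}

\begin{proof}
Any other $\varphi$ is $a_{\theta'}\varphi$ for a character $\theta'$ of $A_\varrho(k)$. This multiplies $\prod\chi_v(a_v)$ by $\theta'(\prod_{v\in\Theta^-}v(a_v))=\theta'(z_s)$. By Tate duality it also multiplies $\nu$ by $\theta'(z_s)$. So $E$ is unchanged.

Replace $\lambda$ by $\lambda'$, and put $x_v=a_v'/a_v\in k_{\pm v}^\times$. Since $V_\Theta$ is symplectic, $\chi_{-v}=\chi_v^{-1}$, and $\chi_v$ restricts to $\eta_v$ when $v$ is symmetric. So $E$ is multiplied by
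\begin{equation}\label{eq:ratio}
\prod_{v\in\Theta^-/\Gamma_k\text{ symmetric}}\eta_v(x_v).
\end{equation}
The cocycle in $C$ is multiplied by $\tau\mapsto\prod_{v\in\Theta/\pm}v(x_v)^{n_{\varrho(\tau)}(v)}$. This comes from the torus with cocharacter lattice $\bigoplus_{\Theta/\pm}\Z v$. By Shapiro's lemma, the $H^1$ of that torus is the product of the groups $k_{\pm v}^\times/Nk_v^\times$ over the symmetric orbits. By Corollary \ref{cor:c}(1), the class is $(x_v)$. For symmetric $v$ we have $v(s)=\pm1$, so the pairing with $s$ is again \eqref{eq:ratio}.
\end{proof}

Let $\gamma^\vee$ be a root of $\hat L$, and let $W'$ be the stabilizer of $\gamma$ in $W_L$. It is the Weyl group of a proper Levi subgroup of $\hat L$. The centralizer of $w_\gamma$ in $W_L$ is $\la w_\gamma\ra\times W'$.

\begin{lemma}\label{lem:wall}
If $\varrho$ takes values in $\la w_\gamma\ra\times W'$, and $\varrho'$ is its projection to $W'$, then $\delta(k,\varrho)=\delta(k,\varrho')$.
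\end{lemma}

\begin{proof}
Let $\eta$ be the quadratic character given by the first projection. We may assume $\eta\ne1$. Choose $\lambda$ in general position on the wall of $\gamma$. It serves for both $\varrho$ and $\varrho'$.

\emph{The sign $E$.} Let $\varphi'$ lift $\varrho'$. It acts on the root homomorphism $\iota_\gamma:\SL_2(\C)\to\hat L$ as conjugation by $\operatorname{diag}(m,1)$, for some character $m$. Choose a representation $\varphi_2$ of determinant $m$ that is induced from the quadratic extension of $\eta$, written in monomial form. Then
\[
\varphi=\iota_\gamma\big(\varphi_2\operatorname{diag}(m,1)^{-1}\big)\,\varphi'
\]
is a homomorphism over $\varrho$. Since $\SL_2(\C)$ is simply connected, $\nu(\varphi,s)=\nu(\varphi',s)$.

The space $V_\Theta^-$ is a sum of weight lines fixed by $\iota_\gamma$, on which nothing changes, and of planes with weights $v,v-\gamma^\vee$ for $v\in\Theta_\gamma$. Let $k_v$ be the field of $v$ for $\varrho'$, and let $\eta'$ be the restriction of $\eta$ to $W_{k_v}$. The two actions of $W_{k_v}$ on the plane have the same determinant. Both weights take the value $a_v\in k_v$ at $\lambda$. So this orbit of planes contributes $\eta'(a_v)\epsilon(\eta',\psi\circ\tr)$ to $E(\varphi,\lambda)/E(\varphi',\lambda)$.

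The root number of a quadratic character is the Weil index of its norm form. So the product of these contributions is the Weil index of $q\otimes N_\eta$, where $q(x)=\sum_{v\in\Theta_\gamma}a_vx_v^2$ on the space of $\varrho'$-equivariant families $(x_v)$. Now $a_{\gamma^\vee-v}=-a_v$. Hence the families with $x_v=x_{\gamma^\vee-v}$ form a Lagrangian subspace, and the Weil index is $1$.

\emph{The sign $C$.} By Corollary \ref{cor:c}(2), the two cocycles have the same image in $A/\gamma^\vee(\Gm)$. If $\gamma^\vee$ is primitive, then $s$ lies in the dual of this quotient, and we are done.

Otherwise $\gamma^\vee=2e$ and $A=\ker\gamma\times e(\Gm)$. It suffices to show that $\gamma\circ c^0$ is a coboundary on the wall. For $w\in W'$, the cocycle relation for $ww_\gamma=w_\gamma w$ gives $\gamma(c_w^0)^2=(wf/f)^2$. So $\gamma(c_w^0)=\varepsilon(w)\,wf/f$ for a sign character $\varepsilon$ of $W'$.

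Let $w_{\gamma'}\in W'$ be a reflection. We claim that no $v\in\Theta$ lies in the span of $\gamma^\vee$ and $\gamma'^\vee$. By Lemma \ref{lem:tri}, such a $v$ would be $\pm e\pm\frac12\gamma'^\vee$. Both terms would be weights of standard representations of symplectic factors, so $\la2\rho_X^+,v\ra$ would be even. This is false.

Hence $c^0$ and $f^{\pm1}$ are regular at a general point of the intersection of the two walls. There $c^0_{w_{\gamma'}}\in\gamma'^\vee(\Gm)\subset\ker\gamma$ and $w_{\gamma'}f=f$. So $\varepsilon(w_{\gamma'})=1$, and $\varepsilon$ is trivial. Since also $\gamma(c^0_{w_\gamma})=f^{-2}$, the cocycle $\gamma\circ c^0$ is the coboundary of $f$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:CE}]
We show that $\delta=1$ for all $k$ at once, by induction on $\hat L$. Clearly $\delta$ depends only on the conjugacy class of $\varrho$, and it equals $1$ if $\varrho$ is trivial.

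It also equals $1$ if $\varrho$ is unramified and the residue characteristic is large. Indeed, take $\varphi$ and $\psi$ unramified, and $\lambda$ such that all $a_v$ are units. Then every factor of $E$ is $1$, and $C=1$ by Lang's theorem.

The quotient $\fa^*/W_L$ is an affine space over $\Q$. A point outside the discriminant defines a $W_L$-torsor, and hence a homomorphism $\varrho$. Over a local field every $\varrho$ arises in this way, from a nonempty open set of points. Let $U$ be the complement of the image of the points lying on two or more walls. Its complement has codimension at least $2$. Hence $U(K)$ is dense in the finite adelic points of $U$, for every number field $K$ \cite[Proposition 3.6]{CX}.

Choose a totally imaginary $K$ with a completion $K_{\mathfrak p_0}=k$. Let $P$ be a finite set of finite places containing $\mathfrak p_0$ and all places of small residue characteristic. Choose a point of $U(K)$ that gives $\varrho$ at $\mathfrak p_0$, gives the trivial homomorphism at the other places of $P$, and is an integral point of $U$ outside $P$. It defines $\varrho_K:\Gamma_K\to W_L$.

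Let $\mathfrak p\notin P$. The inertia group at $\mathfrak p$ fixes the reduction of a preimage of our point in $\fa^*$. So its image is trivial or is generated by one reflection $w_\gamma$. In the first case $\delta=1$ at $\mathfrak p$. In the second case the decomposition group centralizes $w_\gamma$, and $\delta=1$ by Lemma \ref{lem:wall} and induction.

It remains to prove a product formula. The field $K$ has strict cohomological dimension $2$, so $H^2(\Gamma_K,\hat A_{\rm tors})=H^3(\Gamma_K,X^*(A))=0$. Therefore $\varrho_K$ has a lift $\varphi$ with finite image. Choose a global $\lambda$ with all $a_v\ne0$. The following products over all places equal $1$:
\begin{itemize}
\item the product of the $C$, by global Tate--Nakayama duality;
\item the product of the $\nu$, by reciprocity for the Brauer group;
\item the product of the $\epsilon(\C[\Theta^-])$, because Dedekind zeta functions have root number $1$;
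\item the product of the $\chi_v(a_v)$, because the $\chi_v$ are Hecke characters.
\end{itemize}
The complex places contribute nothing. Hence $\delta(k,\varrho)=1$.
\end{proof}

\subsection{The proof of Theorem \ref{main}(2)}
Let $\phi_X$ be a lift of index $i=W_X$ with values in $\hat L=\hat G_{X,s}$. We may assume that $\lambda=\varpi^{-2n}\lambda_i$. By \eqref{eq:ci} and Corollary \ref{cor:c},
\[
\omega_{\phi_X}(s)^{-1}=C(\varrho,\lambda_i)\,\la c^1\circ\varrho,s\ra.
\]
By \eqref{eq:ratio} we have $C(\varrho,\lambda_i)=C(\varrho,\lambda)$.

Let $v$ be a weight of $V_X$. Its kernel in $\fa^*$ is a root wall, or a translate of $\fa_Y^*$ for the open orbit $Y$ in a color of type T. So $a_v=\la\lambda,v\ra$ tends to infinity with $n$. By Step 4 of Proposition \ref{prop:lift}, $\chi_v(\exp x)=\psi_v(a_vx)$ on a fixed neighborhood of $0$, where $\psi_v=\psi\circ\tr_{F_v/F}$. The Gauss sum of $\chi_v$ has its only stationary point at $a_v$. Substituting $a_v\exp x$ gives the standard formula
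\begin{equation}\label{eq:gauss}
\epsilon(\chi_v,\psi_v)=\chi_v(a_v)^{-1}\,\psi_v(a_v)\,\gamma\big(\psi_v(\tfrac12a_vx^2)\big),
\end{equation}
where $\gamma$ is the Weil index.

Take the product over $\Theta^-/\Gamma$. We have $\sum_{\Theta^-}a_v=0$, and the form $\sum a_vx_v^2$ has the Lagrangian subspace $x_v=x_{-v}$. By inductivity of root numbers,
\[
\epsilon(V_\Theta^-\circ\phi_X)=\epsilon(\C[\Theta^-])\prod_{v\in\Theta^-/\Gamma}\chi_v(a_v)^{-1}.
\]
So Proposition \ref{prop:CE} gives $C(\varrho,\lambda)=\nu(\phi_X,s)\,\epsilon(V_\Theta^-\circ\phi_X)$.

The cocycle $c^1$ is a product of one cocycle $w(t)/t$ for each $k_\sigma$. Suppose $k_\sigma\in F^\times$. Then $\gamma(t)\in F^\times$ for every coroot $\gamma$ of $\hat L$. So the restriction of the cocycle to $W_L$ lifts to the torus whose cocharacter lattice is spanned by the roots of $\hat L$. These roots are trivial on $s$, so the pairing with $s$ is $1$.

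Suppose $\sigma$ is inert, and put $d=k_\sigma^2$. The cocycle takes the value $e(d)$ at $w_\sigma$, where $e=\sigma^\vee/2$, and the value $1$ at the other simple reflections. The calculation that gave \eqref{eq:ratio} shows that its pairing with $s$ is $\prod\eta_v(d)$, over the symmetric orbits of weights of $\std_\sigma^-$. On the other hand $\epsilon(\std_\sigma^-\circ\phi_X)^2=1$, so \eqref{eq:gauss} gives
\[
\epsilon\big((\std_\sigma^-\circ\phi_X)\otimes(1\oplus\eta_\sigma)\big)=\prod_{v\bmod\pm\Gamma}(d,-a_v^2)_{F_{\pm v}}=\eta_\sigma(-1)^{\dim\std_\sigma^-/2}\prod_{v\text{ symmetric}}\eta_v(d).
\]
Here $(\,,)$ is the Hilbert symbol, and we used $F_v=F_{\pm v}(a_v)$.

Multiplying these formulas gives $\omega_{\phi_X}(s)^{-1}=\epsilon_X(\phi_X,s)$. This is a sign, so the theorem follows. \qed

\subsection{The proof of Corollaries \ref{cor1} and \ref{cor2}}
Suppose $Z_{G,H}=1$. Since $S$ is elliptic, $S_{0,i}$ is anisotropic. So $Z_{\phi_X}$ has finite index in $Z_\phi$, and $S_{\phi_X}\subset S_\phi$. Summing Theorem \ref{main}(1) over the packet gives $\sum_{\phi_X}[Z_\phi:Z_{\phi_X}]$. The lifts are the $Z_\phi$-orbits on the fixed points of $\phi$ on $\hat G/\hat G_X$, and the $Z_{\phi_X}$ are their stabilizers. This proves Corollary \ref{cor1}.

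For the models of Corollary \ref{cor2}, the types of the simple roots and the colors are computed in \cite{WZ2}. The group $\hat G_X$ is the whole dual group, and its derived group is simply connected. So there is one lift, and Theorem \ref{main} gives the first two assertions.

In each model there is one triangle and no inert root. Except for the first model, $V_X=\rho_X$. For central $s$ acting by $-1$ we then have $z_s=1$. This is clear when $G/Z_{G,H}$ is adjoint. In the other cases $V_X$ is the tensor product of an eight-dimensional orthogonal similitude representation and a symplectic similitude representation, so the sum of half of its weights is even.

In the first model $V_X=\wedge^2\otimes\std_2$, and the sum of half of its weights is congruent modulo $2$ to the determinant of $\GL_4$. So $\nu$ is the root number of the remaining summand $\std_4\oplus\std_4^\vee$ of $\rho_X$.

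In all cases $\omega_\phi$ is trivial on the center of the dual group if and only if $\epsilon(\frac12,\rho_X\circ\phi)=1$. By Kottwitz's description of $H^1(F,G/Z_{G,H})$, this is the condition that the distinguished member lives on the split group. \qed

\end{document}
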